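\documentclass[10pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theore]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\TT}{\mathcal T}
\newcommand{\MM}{\mathcal M}
\newcommand{\GG}{\mathcal G}
\newcommand{\RR}{\mathcal R}
\newcommand{\NN}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\tend}{t_{\rm end}}
\newcommand{\Rey}{\mathr{Re}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\enorm}[1]{|\!|\!| #1|\!|\!|}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\cl}{cl}

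\title[Optimal space-time adaptivity for the Navier--Stokes equations]{Adaptive local time stepping for the Navier--Stokes equations converges with optimal rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Proofs of optimal rates for adaptive mesh refinement usually rest on quasi-orthogonality, which Feischl and Niederkofler~\cite{fn} derive for strongly monotone, Lipschitz continuous problems. The time-dependent incompressible Navier--Stokes equations lie outside this class. We show that a maximum marking with memory needs only one inequality from the equation, and we prove this inequality for a standard finite element scheme with local refinement in space and time. Consequently, the averaged adaptive solutions approximate every strong solution, in two or three dimensions, with each rate $s<1/2$ that the best meshes permit for velocity, pressure and data. For the implicit Euler method these are all possible rates. Neither small data nor a fine initial mesh is required. On arbitrary Lipschitz polygons with regular data, the adaptive implicit Euler error is, up to a constant, the smallest possible on meshes of the same size.
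\end{abstract}
\maketitle

\section{Main result}\label{sec:main}
Our goal is Theorem~\ref{thm:ns}, a rate optimality result for the Navier--Stokes equations. We begin with the part of the argument that does not involve the equation.

Consider a set of \emph{cells} and finite nonempty subsets $\TT_0,\TT_1,\ldots$ of it, called meshes. Each mesh carries an error $E_\ell\ge0$ and indicators $\eta_\ell(K)\ge0$, $K\in\TT_\ell$. For nonnegative numbers $a(K)$ we write $a(\mathcal U):=(\sum_{K\in\mathcal U}a(K)^2)^{1/2}$. In step $\ell$, every element $K\in\TT_\ell$ receives a credit $c_\ell(K)$. It is marked once its total credit reaches a fixed parameter $0<\theta\le1$:
\begin{align}\label{eq:mark}
c_\ell(K):=\frac{\eta_\ell(K)^2}{\max_{K'\in\TT_\ell}\eta_\ell(K')^2},\qquad
\MM_\ell:=\Big\{K\in\TT_\ell\,:\,\sum_{j=0}^\ell c_j(K)\ge\theta\Big\}.
\end{align}
Here $c_j(K):=0$ for $K\notin\TT_j$. If all indicators vanish, one arbitrary element receives the credit $1$ and the others receive $0$. Marked cells do not belong to any later mesh. Without the terms $j<\ell$, the rule~\eqref{eq:mark} is the classical maximum marking. We set
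\begin{align}\label{eq:weights}
\lambda_\ell:=\sum_{K\in\TT_\ell}c_\ell(K)\in[1,\#\TT_\ell],\qquad \Lambda_\ell:=\sum_{j=0}^\ell\lambda_j .
\end{align}
Suppose that from some step $\ell_0$ on there are numbers $\eps_\ell(K)\ge0$, unknown to the algorithm, with two properties:
\begin{itemize}
\item Correlation: For some $C_{\rm cor}>0$ and all $\ell\ge\ell_0$,
\begin{align}\label{eq:cor}
E_\ell^2+\eta_\ell(\TT_\ell)^2\le C_{\rm cor}\sum_{K\in\TT_\ell}\eta_\ell(K)\,\eps_\ell(K).
\end{align}
\item Localization: There are $C_{\rm loc}>0$, numbers $\sigma_0\ge\sigma_1\ge\ldots\ge0$, and sets of cells $\GG_0,\GG_1,\ldots$ with
\begin{align}\label{eq:loc}
\#\GG_n\le C_{\rm loc}\,n,\qquad \eps_\ell(\TT_\ell\setminus\GG_n)\le C_{\rm loc}\,\sigma_n\qquad\text{for all }n\ge0,\ \ell\ge\ell_0.
\end{align}
\end{itemize}
In the application, $\eps_\ell(K)$ is a local interpolation error of the exact solution, and $\sigma_n$ is the best approximation error with $n$ additional elements.

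\begin{theorem}\label{thm:abstract}
We have $\theta\sum_{j=0}^\ell\#\MM_j\le\Lambda_\ell$. Moreover, with a constant $C$ depending only on $C_{\rm cor}$ and $C_{\rm loc}$,
\begin{align*}
\Big(\frac1{\Lambda_\ell}\sum_{j=\ell_0}^\ell\lambda_jE_j^2\Big)^{1/2}
\le C\Big(\frac1N+\frac1{\Lambda_\ell}\Big)^{1/2}\sum_{n=0}^{N-1}\frac{\sigma_n}{\sqrt{n+1}}
\qquad\text{for all }\ell\ge\ell_0,\ N\in\N.
\end{align*}
\end{theorem}

Like the argument in~\cite{fn}, the proof works with weighted means over many steps, but it never compares two discrete solutions. If the error is much larger than $\sigma_N$, correlation forces a definite share of the estimator to lie in one of the sets $\GG_n$ with $n\le N$. That set then receives the same share of the credit. Since a cell can absorb only a bounded credit, this cannot happen often. The share may be small when $n\ll N$, but then $\GG_n$ is small as well.

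\begin{proof}[Proof of Theorem~\ref{thm:abstract}]
\textbf{Step 1:} A marked cell has received a credit of at least $\theta$, and no cell is marked twice. This is the first claim. The total credit of a cell never exceeds $\theta+1\le2$. Hence the shares $\pi_j(\GG):=\lambda_j^{-1}\sum_{K\in\GG}c_j(K)$ satisfy
\begin{align}\label{eq:capacity}
\sum_{j=0}^\ell\lambda_j\pi_j(\GG)\le2\,\#\GG
\qquad\text{and}\qquad
\eta_j(\TT_j\cap\GG)=\pi_j(\GG)^{1/2}\eta_j(\TT_j).
\end{align}

\textbf{Step 2:} Let $2^b\le N<2^{b+1}$ and $n_i:=2^i-1$. Since $\GG_0=\emptyset$, every cell lies outside $\GG_{n_b}$ or in $\GG_{n_{i+1}}\setminus\GG_{n_i}$ for some $0\le i<b$. We split the sum in~\eqref{eq:cor} accordingly and use Cauchy--Schwarz and~\eqref{eq:loc}. The left-hand side of~\eqref{eq:cor} is at least $E_j\eta_j(\TT_j)$, so
\begin{align*}
E_j\le C_{\rm cor}C_{\rm loc}\Big(\sigma_{n_b}+\sum_{i=0}^{b-1}\pi_j(\GG_{n_{i+1}})^{1/2}\sigma_{n_i}\Big)\qquad\text{for }j\ge\ell_0.
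\end{align*}
This also holds if $\eta_j(\TT_j)=0$, because then $E_j=0$.

\textbf{Step 3:} Minkowski's inequality with the weights $\lambda_j/\Lambda_\ell$ and~\eqref{eq:capacity} give
\begin{align*}
\Big(\frac1{\Lambda_\ell}\sum_{j=\ell_0}^\ell\lambda_jE_j^2\Big)^{1/2}
\lesssim\sigma_{n_b}+\sum_{i=0}^{b-1}\Big(\frac{2^i}{\Lambda_\ell}\Big)^{1/2}\sigma_{n_i}
\lesssim\Big(\frac1N+\frac1{\Lambda_\ell}\Big)^{1/2}\sum_{i=0}^b2^{i/2}\sigma_{n_i}.
\end{align*}
By monotonicity, $2^{i/2}\sigma_{n_i}\le2\sum_{2^{i-1}<n+1\le2^i}\sigma_n/\sqrt{n+1}$, and the second claim follows.
\end{proof}

If $\sigma_n\lesssim(n+1)^{-s}$ with $s<1/2$, the bound is of order $\Lambda_\ell^{-s}$. Under~\eqref{eq:cor} and~\eqref{eq:loc} alone, no marking rule guarantees a rate above $1/2$. To see this, let $\TT_0$ contain a hidden cell $K_\star$ with $\eps(K_\star)=2$, and let $\eps=0$ elsewhere. As long as $K_\star$ is among $z$ surviving initial cells, give each of them the indicator $1/z$, give all other cells the indicator $0$, and set $E=z^{-1/2}$. Afterwards let $E$ and all indicators vanish. Both assumptions hold with $\sigma_0=2$ and $\sigma_1=0$. Yet for a deterministic rule, $K_\star$ may be the last initial cell to be refined.

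\section{Application to locally refined space-time meshes}\label{sec:mesh}
\noindent
This section verifies localization. Let $\Omega\subset\R^d$, $d\in\{2,3\}$, be a bounded polygonal or polyhedral Lipschitz domain and $Q:=(0,\tend)\times\Omega$. We write $\norm{\cdot}_D$ and $(\cdot,\cdot)_D$ for the norm and inner product of $L^2(D)$ and omit $D=Q$. In this notation, a set of elements stands for their union. The operator $\nabla$ acts in space, and $\partial_t$ is applied elementwise.

Let $(\mathcal S_L)_{L\ge0}$ be nested, conforming, uniformly shape regular triangulations of $\Omega$ into simplices of diameter $\simeq2^{-L}$. Let $\mathcal I_L$ be the partition of $[0,\tend]$ into $4^L$ equal intervals. A \emph{cell of level $L$} is a closed prism $K=I_K\times S_K$ with $I_K\in\mathcal I_L$ and $S_K\in\mathcal S_L$. We set $h_K:=2^{-L}$ and $t_K:=\min I_K$. A \emph{mesh} $\TT$ is a partition of $\overline Q$ into finitely many cells, its \emph{elements}, in which touching elements differ by at most one level. The time step may thus vary in space. The cells of level zero form $\TT_0$.

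Let $\RR(\TT)$ be the set of \emph{refined} cells, that is, of cells which strictly contain an element. The sets $\RR(\TT)$ are exactly the finite sets $\RR$ of cells with the property
\begin{align}\label{eq:graded}
C\in\RR\text{ has level }L\ge1\quad\Longrightarrow\quad\text{all cells of level $L-1$ that touch $C$ lie in }\RR.
\end{align}
Let $\cl(K)$ be the smallest set with this property that contains $K$. To \emph{refine} $K\in\TT$ means to add $\cl(K)$ to $\RR(\TT)$. The argument of~\cite{bdd} gives the usual closure estimate; see~\cite{mss} for related prismatic meshes.

\begin{lemma}[Closure]\label{lem:closure}
If $\TT_{j+1}$ arises from $\TT_j$ by refining the elements of $\MM_j'\subseteq\TT_j$, then $\#\TT_\ell\lesssim1+\sum_{j<\ell}\#\MM_j'$.
\end{lemma}

\begin{proof}
Let $\MM':=\bigcup_{j<\ell}\MM_j'$, and let $\rho(C,K)$ be the parabolic distance $|t-t'|^{1/2}+|x-x'|$ of the barycenters of two cells. By a geometric series, there is $c>0$ such that $\rho(C,K)\le c\,h_C$ whenever $C$ or its parent lies in $\cl(K)$. Set $a(C,K):=h_K/h_C$ if $h_K\le h_C$ and $\rho(C,K)\le2c\,h_C$, and $a(C,K):=0$ otherwise. Then $\sum_Ca(C,K)\lesssim1$ for every $K$.

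Given $C\in\RR(\TT_\ell)$, choose $K_0\in\MM'$ with $C\in\cl(K_0)$. As long as $h_{K_i}<h_C$, the parent of $K_i$ lies in $\cl(K_{i+1})$ for some $K_{i+1}\in\MM'$ from an earlier step, and $h_{K_{i+1}}\le2h_{K_i}\le h_C$. This chain ends at some $K_n$ with $h_{K_n}=h_C$. If all $K_i$ satisfy $\rho(C,K_i)\le2c\,h_C$, then $a(C,K_n)=1$. Otherwise, the first index $i$ that violates this bound satisfies $2c\,h_C<c\,h_C+c\sum_{i'<i}h_{K_{i'}}$. In both cases, $\sum_{K\in\MM'}a(C,K)\ge1$. Summation over $C$ gives $\#\RR(\TT_\ell)\lesssim\#\MM'$, and $\#\TT_\ell\lesssim1+\#\RR(\TT_\ell)$.
\end{proof}

Two elements $K,K'\in\TT$ are \emph{neighbors} if $S_K\cap S_{K'}\ne\emptyset$ and $|I_K\cap I_{K'}|>0$. Let $\NN(K)\ni K$ be the set of neighbors of $K$, and let $\NN^i(K)$ be its $i$-th iterate. For fixed $i$, these patches consist of boundedly many elements of comparable size and have bounded overlap.

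For $K$ of level $L$, let $D_K$ be the union of all simplices of $\mathcal S_{L+1}$ that meet $S_K$. By~\eqref{eq:graded}, the elements of $\NN(K)$ cover $I_K\times D_K$. Since $\Omega$ is Lipschitz, $D_K$ is connected through faces, and it has a face on $\partial\Omega$ if $S_K$ meets $\partial\Omega$. It also shares a simplex with $S_{K'}$ for every neighbor $K'$. Let $\mu_Kw(t)$ be the mean of $w(t)$ over $S_K$. For $w\in L^2(0,\tend;H_0^1(\Omega))$, the inequalities of Poincar\'e and Friedrichs give
\begin{align}
\norm{w-\mu_{K'}w}_{(I_K\cap I_{K'})\times S_K}&\lesssim h_K\norm{\nabla w}_{\NN(K)}&&\text{for }K'\in\NN(K),\label{eq:poincare}\\
\norm{w}_K&\lesssim h_K\norm{\nabla w}_{\NN(K)}&&\text{if }S_K\cap\partial\Omega\ne\emptyset.\label{eq:friedrichs}
\end{align}

Fix polynomial degrees $q\ge0$ and $k,m\ge1$. Define
\begin{align*}
X^k(\TT):=\{w\in L^2(0,\tend;H^1(\Omega)):w|_K\in\PP^q(I_K)\otimes\PP^k(S_K)\text{ for all }K\in\TT\}
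\end{align*}
and $X_0^m(\TT):=X^m(\TT)\cap L^2(0,\tend;H^1_0(\Omega))$. We use the local norm
\begin{align*}
|w|_K^2:=h_K^{-2}\norm{w}_K^2+\norm{\nabla w}_K^2+h_K^2\norm{\partial_tw}_K^2.
\end{align*}
The next construction follows the idea of hierarchical quasi-interpolation~\cite{sm}.

\begin{lemma}[Interpolation]\label{lem:interp}
There are linear maps $\Pi\colon L^2(Q)\to X^k(\TT)$ and $\Pi_0\colon L^2(Q)\to X_0^m(\TT)$ with the following properties for all $K\in\TT$.
\begin{itemize}
\item[(i)] $\norm{\Pi w}_K+\norm{\Pi_0w}_K\lesssim\norm{w}_{\NN^2(K)}$.
\item[(ii)] Suppose that each element of $\NN^2(K)$ is contained in an element of a mesh $\TT'$. Then, on $K$, we have $\Pi w=w$ for $w\in X^k(\TT')$ and $\Pi_0w=w$ for $w\in X_0^m(\TT')$.
\item[(iii)] $|w-\Pi_0w|_K\lesssim\norm{\nabla w}_{\NN^3(K)}+h_K\norm{\partial_tw}_{\NN^3(K)}$ for all $w\in L^2(0,\tend;H_0^1(\Omega))$ with $\partial_tw\in L^2(K')$ for each $K'\in\NN^3(K)$.
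\end{itemize}
\end{lemma}

\begin{proof}
\textbf{Step 1:} A \emph{node} of level $L$ is a pair $(I,\xi)$, where $I\in\mathcal I_L$ and $\xi$ is a Lagrange point of $\mathcal S_L$. Its cells are the prisms $I\times S$ with $\xi\in S\in\mathcal S_L$. The node is \emph{free} if at least one of its cells is an element and none is strictly contained in an element. For each free node, fix one such element.

Starting from $w_{-1}:=0$, we define $w_L$ in the discrete space on the uniform mesh of level $L$ through its nodal values $w_L(\cdot,\xi)\in\PP^q(I)$. At a free node, we take the value of the $L^2$-projection of $w$ onto the polynomials on the fixed element. At all other nodes, we keep the value of $w_{L-1}$. For $\Pi_0$, the values at points $\xi\in\partial\Omega$ are zero instead. If $K\in\TT$ has level $L$, no node of higher level with a cell in $K$ is free. The sequence is therefore equal to $w_L$ on $K$ from index $L$ on. Its final member defines $\Pi w$ or $\Pi_0w$, respectively.

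\textbf{Step 2:} Let $K\in\TT$ have level $L$. If a node $(I_K,\xi)$ with $\xi\in S_K$ is not free, then $\xi\in S_{K'}$ for a neighbor $K'$ of level $L-1$. Let $F$ be the intersection of $S_{K'}$ with the parent of $S_K$. It is a subsimplex of $\mathcal S_{L-1}$, and $w_L(\cdot,\xi)=w_{L-1}(\cdot,\xi)$ is determined by the nodes $(I_{K'},\xi')$ of level $L-1$ with $\xi'\in F$. Their cells include $K'$ and touch the parent of $K$, so these nodes are free by~\eqref{eq:graded}.

Let $\mathcal D(K)\subseteq\NN^2(K)$ consist of the neighbors of $K$ of level $L$, its neighbors of level $L-1$, and the neighbors of level $L-1$ of the latter. We have shown that $w_L|_K$ depends only on the values of $w$ on $\mathcal D(K)$. Scaling gives $\norm{w_L}_K\lesssim\norm{w}_{\mathcal D(K)}$ and hence~(i). In the situation of~(ii), $w$ is continuous in space and polynomial on the elements of $\mathcal D(K)$. Thus all free nodal values used above are exact, $w_{L-1}=w$ on $I_{K'}\times F$, and $w_L=w$ on $K$.

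\textbf{Step 3:} Let $K^*$ be a neighbor of level $L-1$ if there is one, and $K^*:=K$ otherwise. In the first case, all four cells $I\times S_K$ with $I\subset I_{K^*}$ are elements by~\eqref{eq:graded}, and each is a neighbor of all coarser neighbors of $K$. The time intervals of all elements of $\mathcal D(K)$ lie in $I_{K^*}$. Chaining~\eqref{eq:poincare} through the cells $I\times S_K$ yields
\begin{align*}
\norm{w-\mu_{K^*}w}_{\mathcal D(K)}\lesssim h_K\norm{\nabla w}_{\NN^3(K)}.
\end{align*}
If the simplex of $K$ or of a coarser neighbor meets $\partial\Omega$, then~\eqref{eq:friedrichs} and the same chains give this bound also for $\norm{\mu_{K^*}w}_{K^*}$, and we set $c:=0$. Otherwise, let $c$ be the mean of $w$ over $K^*$. Then $\norm{\mu_{K^*}w-c}_{K^*}\lesssim h_K^2\norm{\partial_tw}_{K^*}$, and no boundary node occurs in Step~2. In both cases, $\Pi_0c=c$ on $K$, and $h_K^{-1}\norm{w-c}_{\mathcal D(K)}$ is bounded by the right-hand side of~(iii). Inverse estimates give $|\Pi_0(w-c)|_K\lesssim h_K^{-1}\norm{w-c}_{\mathcal D(K)}$, which proves~(iii).
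\end{proof}

Now let $u\in L^2(0,\tend;H_0^1(\Omega))^d$ with $\partial_tu\in L^2(Q)^d$, let $p\in L^2(Q)$, and let $f\in L^2(Q)^d$. Denote by $h$ the mesh size function of $\TT$, and by $f_\TT$ the elementwise $L^2$-projection of $f$ onto $(\PP^q\otimes\PP^k)^d$. The best approximation errors are
\begin{align}\label{eq:sigma}
\begin{split}
\err(\TT)^2&:=\min_{v\in X_0^m(\TT)^d}\Big(\norm{\nabla(u-v)}^2+\norm{h\,\partial_t(u-v)}^2\Big)+\min_{\pi\in X^k(\TT)}\norm{p-\pi}^2+\norm{h(f-f_\TT)}^2,\\
\sigma_n&:=\min\{\err(\TT):\TT\text{ is a mesh with }\#\TT\le\#\TT_0+n\}.
\end{split}
\end{align}
Their local counterparts are
\begin{align*}
\eps_\TT(K)^2:=\sum_{K'\in\NN(K)}\Big(|u-\Pi_0u|_{K'}^2+\norm{p-\Pi p}_{K'}^2+h_{K'}^2\norm{f-f_\TT}_{K'}^2\Big).
\end{align*}

\begin{lemma}[Localization]\label{lem:loc}
There are sets of cells $\GG_n$ with $\#\GG_n\lesssim n$ such that $\eps_\TT(\TT\setminus\GG_n)\lesssim\sigma_n$ for all $n\ge0$ and all meshes $\TT$.
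\end{lemma}

\begin{proof}
Let $\TT^*$ attain $\sigma_n$, with minimizers $v^*$ and $\pi^*$. Call $K\in\TT$ \emph{deep} if each element of $\NN^4(K)$ is contained in an element of $\TT^*$. For such $K$, Lemma~\ref{lem:interp}(ii) gives $u-\Pi_0u=(1-\Pi_0)(u-v^*)$ and $p-\Pi p=(1-\Pi)(p-\pi^*)$ on $\NN(K)$. By~(i), (iii) and bounded overlap, the sum of $\eps_\TT(K)^2$ over all deep elements is $\lesssim\sigma_n^2$.

For $n=0$, all elements are deep and we take $\GG_0:=\emptyset$. For $n\ge1$, let $\GG_n$ consist of $\RR(\TT^*)$, the elements of $\TT^*$, and their descendants of at most seven generations. Then $\#\GG_n\lesssim\#\TT^*\lesssim n$. Suppose that $K\in\TT$ lies $g\ge2$ generations below an element of $\TT^*$. Then every element of $\TT$ touching $K$ lies at least $g-2$ generations below one, because in both meshes the levels of touching elements differ by at most one. Hence every $K\in\TT\setminus\GG_n$ is deep.
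\end{proof}

\section{Application to the Navier--Stokes equations}\label{sec:ns}
\noindent
Let $\nu>0$, $f\in L^2(Q)^d$, and $u^0\in V:=\{v\in H_0^1(\Omega)^d:\dive v=0\}$. With $(\nabla w)_{ij}:=\partial_jw_i$ and $B(w,v):=(\nabla w-\nabla w^\top)v$, the Navier--Stokes equations with no-slip boundary conditions read
\begin{align}\label{eq:ns}
\partial_tu-\nu\Delta u+B(u,u)+\nabla p=f,\qquad\dive u=0,\qquad u|_{\partial\Omega}=0,\qquad u(0)=u^0.
\end{align}
This is the rotational form: $B(u,u)=(u\cdot\nabla)u-\frac12\nabla|u|^2$, and $p$ is the Bernoulli pressure. Note that $B(w,v)\cdot v=0$. Throughout, $u$ is a \emph{strong solution}, that is,
\begin{align}\label{eq:strong}
u\in C([0,\tend];V),\qquad\partial_tu\in L^2(Q)^d.
\end{align}
The pressure with zero spatial mean then lies in $L^2(Q)$. For $d=3$, the existence of such a solution is an assumption. From now on, constants may depend on $\nu$, $f$, $u$, the degrees and the hierarchy of cells, but not on the mesh.

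\subsection{Discontinuous Galerkin time stepping with local steps}
\noindent
Let $b_K$ be the product of the barycentric coordinates of $S_K$ on $K$, extended by zero. The pressure space is $X^k(\TT)$, and the velocity space is
\begin{align*}
U(\TT):=X_0^m(\TT)^d+\sum_{K\in\TT}b_K\,(\PP^q\otimes\PP^{k-1})^d .
\end{align*}
For $m=k=1$ this is the MINI element~\cite{abf}. For $m=k+1$ it is the Taylor--Hood element with bubbles, and for $m\ge k+d$ the bubbles are redundant. The choice $q=0$ is the implicit Euler method.

We write $[z](t):=z(t^+)-z(t^-)$ for $0\le t<\tend$. For approximations of $u$, and for $u$ itself, we use the convention $z(0^-):=u^0$. The scheme seeks $u_\TT\in U(\TT)$ and $p_\TT\in X^k(\TT)$ such that, with $J_K:=[u_\TT](t_K)|_{S_K}$,
\begin{align}\label{eq:scheme}
\begin{split}
(\partial_tu_\TT+B(u_\TT,u_\TT)+\nabla p_\TT,v)+\nu(\nabla u_\TT,\nabla v)+\sum_{K\in\TT}(J_K,v(t_K^+))_{S_K}&=(f,v),\\
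(\dive u_\TT,\pi)&=0
\end{split}
\end{align}
for all $v\in U(\TT)$ and $\pi\in X^k(\TT)$. Testing with $u_\TT$ gives
\begin{align}\label{eq:apriori}
\tfrac12\norm{u_\TT(\tend^-)}_\Omega^2+\tfrac12\sum_{K\in\TT}\norm{J_K}_{S_K}^2+\nu\norm{\nabla u_\TT}^2=(f,u_\TT)+\tfrac12\norm{u^0}_\Omega^2,
\end{align}
so the left-hand side is bounded independently of $\TT$. By the same computation, Brouwer's theorem yields a solution in the space of discretely divergence-free velocities. A pressure then exists by linear algebra. We do not need uniqueness, and any solution may be taken. Errors are measured in the energy norm of the scheme,
\begin{align*}
\enorm{z}^2:=\norm{\nabla z}^2+\sum_{0\le t<\tend}\norm{[z](t)}_\Omega^2+\norm{z(\tend^-)}_\Omega^2 .
\end{align*}

Let $r:=f-\partial_tu_\TT+\nu\Delta u_\TT-B(u_\TT,u_\TT)-\nabla p_\TT$ on each element. Let $\jmath$ be the jump of $\nu\partial_nu_\TT$ across the lateral faces $\Gamma_K:=I_K\times(\partial S_K\cap\Omega)$. We use the usual residual indicators, damped by the cell Reynolds number $\Rey_K:=h_K\norm{u_\TT}_{L^\infty(\NN(K))}/\nu$:
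\begin{align}\label{eq:eta}
\eta_\TT(K)^2:=\frac{h_K^2\norm{r}_K^2+h_K\norm{\jmath}_{\Gamma_K}^2}{(1+\Rey_K)^2}+\norm{J_K}_{S_K}^2+\norm{\dive u_\TT}_K^2 .
\end{align}
Starting from $\TT_0$, the adaptive algorithm repeats the following steps for $\ell=0,1,2,\ldots$
\begin{enumerate}
\item Compute a solution $(u_\ell,p_\ell)$ of~\eqref{eq:scheme} on $\TT_\ell$ and its indicators $\eta_\ell(K)$.
\item Determine $\MM_\ell$ by~\eqref{eq:mark}.
\item Refine the elements of $\MM_\ell$ and one element of lowest level to obtain $\TT_{\ell+1}$.
\end{enumerate}
Its output in step $\ell$ is the running mean $\bar u_\ell:=\Lambda_\ell^{-1}\sum_{j=0}^\ell\lambda_ju_j$ with the weights~\eqref{eq:weights}. This is a piecewise polynomial on $\TT_\ell$. The algorithm uses no information about $u$.

\begin{theorem}\label{thm:ns}
Let $d\in\{2,3\}$, let $u$ be a strong solution of~\eqref{eq:ns}, and let $0<\theta\le1$. There is $C>0$ such that for all $\ell\ge0$, with $N:=\#\TT_\ell$ and $\sigma_n$ from~\eqref{eq:sigma},
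\begin{align}\label{eq:main}
\enorm{u-\bar u_\ell}\le\Big(\frac1{\Lambda_\ell}\sum_{j=0}^\ell\lambda_j\enorm{u-u_j}^2\Big)^{1/2}
\le\frac{C}{\sqrt N}\Big(1+\sum_{n=0}^{N-1}\frac{\sigma_n}{\sqrt{n+1}}\Big).
\end{align}
In particular, $\sigma_n=\mathcal O(n^{-s})$ implies $\enorm{u-\bar u_\ell}=\mathcal O(N^{-s})$ for $0<s<1/2$, and $\enorm{u-\bar u_\ell}=\mathcal O(N^{-1/2}\log N)$ for $s=1/2$. If $q=0$ and $u$ is not stationary, the first implication holds for every $s>0$.
\end{theorem}

The usual rate for smooth solutions on these meshes is $\min\{m,k+1,2q+1\}/(d+2)$. The theorem therefore also reaches the full order of second-order schemes, up to a logarithm if $d=2$.

\subsection{Application of the abstract result}
\noindent
It remains to verify correlation.

\begin{proposition}\label{prop:cor}
There is $L_0\in\N$ with the following property. If all elements of a mesh $\TT$ have level at least $L_0$, then every solution of~\eqref{eq:scheme} satisfies
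\begin{align*}
\enorm{u-u_\TT}^2+\eta_\TT(\TT)^2\lesssim\sum_{K\in\TT}\eta_\TT(K)\,\eps_\TT(K).
\end{align*}
\end{proposition}

The obstacle is Gronwall's lemma. With local time steps, we cannot cut off test functions at arbitrary times or multiply them by smooth exponential weights. Doing so destroys the orthogonality between $p_\TT$ and $\dive u_\TT$, and we have no bound for the pressure error. We therefore work on the slabs of level $L_0$. The rotational form reduces the convective term to finitely many solenoidal modes of the error. These modes do not see the pressure, and they are small on a short slab.

\begin{proof}
Let $\tau:=4^{-L_0}\tend$, $t_i:=i\tau$, and $Q_i:=(t_{i-1},t_i)\times\Omega$. Let $\TT^i$ be the set of elements in $\overline{Q_i}$. Neighbors lie in the same slab, and multiplication by $\mathbf 1_{Q_i}$ preserves the discrete spaces. We drop the index of $\eta_\TT$ and $\eps_\TT$, and set $e:=u-u_\TT$ and $w:=u-\Pi_0u$. Note that $[e](t_K)=-J_K$ on $S_K$. Define
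\begin{align*}
y_i:=\norm{e(t_i^-)}_\Omega^2,\quad
D_i^2:=\norm{\nabla e}_{Q_i}^2+\sum_{K\in\TT^i}\norm{J_K}_{S_K}^2,\quad
H_i:=\eta(\TT^i),\quad
Z_i:=\sum_{K\in\TT^i}\eta(K)\eps(K).
\end{align*}
Then $y_0=0$. All hidden constants in this proof are independent of $L_0$.

\textbf{Step 1} (the residual)\textbf{:} Let $\phi\in L^2(0,\tend;H_0^1(\Omega))^d$ have an elementwise time derivative in $L^2$. Integration by parts in space and~\eqref{eq:ns} give
\begin{align}\label{eq:res}
\begin{split}
R^\circ(\phi)&:=\sum_{K\in\TT}\Big((r,\phi)_K-\tfrac12(\jmath,\phi)_{\Gamma_K}\Big)\\
&\phantom{:}=(\partial_te,\phi)+\nu(\nabla e,\nabla\phi)+(B(u,u)-B(u_\TT,u_\TT),\phi)-(p-p_\TT,\dive\phi).
\end{split}
\end{align}
By~\eqref{eq:scheme}, the functional $R(\phi):=R^\circ(\phi)-\sum_K(J_K,\phi(t_K^+))_{S_K}$ vanishes on $U(\TT)$. The trace inequalities $h_K^{-1/2}\norm{\phi}_{\Gamma_K}+\norm{\phi(t_K^+)}_{S_K}\lesssim|\phi|_K$ show
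\begin{align}\label{eq:resbound}
|R(\phi)|\lesssim\sum_{K\in\TT}(1+\Rey_K)\,\eta(K)\,|\phi-v|_K\qquad\text{for all }v\in U(\TT).
\end{align}
We will use both decompositions
\begin{align}\label{eq:split}
B(u,u)-B(u_\TT,u_\TT)=B(e,u_\TT)+B(u,e)=B(e,u)+B(u_\TT,e)
\end{align}
and the inverse estimate
\begin{align}\label{eq:rey}
\Rey_K\lesssim h_K^{-d/2}\norm{u_\TT}_{\NN(K)}.
\end{align}

\textbf{Step 2} (the estimator)\textbf{:} We claim that
\begin{align}\label{eq:eff}
H_i^2\lesssim D_i^2+Z_i .
\end{align}
Set
\begin{align*}
\xi(K)^2:=\norm{\nabla e}_K^2+\norm{J_K}_{S_K}^2+\int_{I_K}\norm{\nabla u(t)}_{S_K}^2\norm{e(t)}_{L^6(\Omega)}^2\,dt.
\end{align*}
Sobolev's inequality and~\eqref{eq:strong} give $\xi(\TT^i)\lesssim D_i$. Fix $K$ and abbreviate $A:=(1+\Rey_K)\big(\xi(\NN(K))+\eps(K)\big)$.

Consider test functions $\phi$ that are supported in one or two cells of size comparable to $h_K$ inside $\NN(K)$ and are polynomials of bounded degree on these cells. We have
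\begin{align*}
|(B(e,u_\TT),\phi)|\lesssim\Rey_K\,\xi(\NN(K))\,h_K^{-1}\norm{\phi},\qquad
|(B(u,e),\phi)|\lesssim\xi(\NN(K))\,h_K^{-d/6}\norm{\phi}.
\end{align*}
The second bound uses H\"older's inequality in space with the exponents $2,6,3$ and an inverse estimate. Define the piecewise polynomial $g:=\partial_t(\Pi_0u-u_\TT)+\nabla(\Pi p-p_\TT)$. Then~\eqref{eq:res}, \eqref{eq:split} and inverse estimates yield
\begin{align}\label{eq:local}
|R^\circ(\phi)-(g,\phi)|\lesssim A\,h_K^{-1}\norm{\phi}.
\end{align}
On $K'\in\NN(K)$, write $g=g_0+g_1$ with $g_1:=\partial_t(1-\mu_{K'})(\Pi_0u-u_\TT)$. Then $g_0\in(\PP^q\otimes\PP^{k-1})^d$. An inverse estimate in time and Poincar\'e's inequality give $h_K\norm{g_1}_{K'}\lesssim\norm{\nabla(e-w)}_{K'}\lesssim A$. The function $\phi:=b_{K'}g_0$ lies in $U(\TT)$, so $|R^\circ(\phi)|=|(J_{K'},\phi(t_{K'}^+))_{S_{K'}}|\lesssim Ah_K^{-1}\norm{\phi}$. With~\eqref{eq:local} we obtain $\norm{g_0}_{K'}^2\lesssim(g_0,\phi)\lesssim Ah_K^{-1}\norm{g_0}_{K'}$. Hence $h_K\norm{g}_{\NN(K)}\lesssim A$, and~\eqref{eq:local} holds without the term $(g,\phi)$.

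We finish with the bubble technique of~\cite{verfuerth}. The choice $\phi=b_{K'}(r-f+f_\TT)$ gives $h_K\norm{r}_{\NN(K)}\lesssim A$. The set $\Gamma_K$ consists of boundedly many faces $F$, each shared by two cells of equal level that lie inside elements of $\NN(K)$. On $F$, the jump $\jmath$ is a polynomial. Let $\phi$ be the spatial face bubble times a polynomial extension of $\jmath|_F$ with $\norm{\phi}\lesssim h_K^{1/2}\norm{\jmath}_F$. Then $\norm{\jmath}_F^2\lesssim(\jmath,\phi)_F=(r,\phi)-R^\circ(\phi)$, so $h_K^{1/2}\norm{\jmath}_F\lesssim A$. Since also $\dive u_\TT=-\dive e$, we arrive at $\eta(K)\lesssim\xi(\NN(K))+\eps(K)$. Multiplying by $\eta(K)$ and summing gives $H_i^2\lesssim H_iD_i+Z_i$, which proves~\eqref{eq:eff}.

\textbf{Step 3} (the convective term)\textbf{:} There is a finite set $\Phi\subset C_c^\infty(\Omega)^d$ of divergence-free fields such that
\begin{align}\label{eq:compact}
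|(B(z,u(t)),z)_\Omega|\le\frac\nu2\norm{\nabla z}_\Omega^2+\sum_{\varphi\in\Phi}(z,\varphi)_\Omega^2
\qquad\text{for all }z\in H_0^1(\Omega)^d,\ t\in[0,\tend].
\end{align}
Indeed, let $(\psi_j)$ be a sequence of such fields that is $L^2$-dense among them. If the claim fails, then for every $n$ there are $s_n\in[0,\tend]$ and $z_n$ with $\norm{\nabla z_n}_\Omega=1$ and
\begin{align*}
|(B(z_n,u(s_n)),z_n)_\Omega|>\frac\nu2+n\sum_{j\le n}(z_n,\psi_j)_\Omega^2 .
\end{align*}
The left-hand side is bounded. Along a subsequence, $z_n\to z$ weakly in $H_0^1$ and strongly in $L^3$, and $u(s_n)$ converges in $L^6$. The limit $z$ is orthogonal to all $\psi_j$. It is therefore orthogonal to $\partial_j\chi\,\mathbf e_i-\partial_i\chi\,\mathbf e_j$ for all $\chi\in C_c^\infty(\Omega)$, which means $\nabla z=\nabla z^\top$. Thus $\nabla z_n-\nabla z_n^\top\to0$ weakly in $L^2$, while $z_n\otimes u(s_n)$ converges strongly in $L^2$. The left-hand side tends to zero, a contradiction.

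\textbf{Step 4} (the solenoidal modes)\textbf{:} Fix $\varphi\in\Phi$ and let $a(t):=(e(t),\varphi)_\Omega$ on $I:=(t_{i-1},t_i)$. We claim that
\begin{align}\label{eq:modes}
\norm{a}_I^2\lesssim\tau\,(y_{i-1}+D_i^2+H_i^2).
\end{align}
Let $\vartheta(t):=\int_t^{t_i}a$, so that $|\vartheta|\le M:=\tau^{1/2}\norm{a}_I$. We test~\eqref{eq:res} with $\phi:=\mathbf 1_{Q_i}\vartheta\varphi$. The pressure term vanishes, and integration by parts in time gives
\begin{align*}
\norm{a}_I^2=\vartheta(t_{i-1})\,(e(t_{i-1}^-),\varphi)_\Omega-\nu(\nabla e,\nabla\phi)-(B(e,u)+B(u_\TT,e),\phi)+R(\phi).
\end{align*}
Both $\phi$ and $\nabla\phi$ are pointwise $\lesssim M$, and $\norm{u}+\norm{\nabla u_\TT}\lesssim1$ by~\eqref{eq:apriori}. The first three terms are therefore $\lesssim M(y_{i-1}^{1/2}+D_i)$.

For the last term, note that $\phi-\Pi_0\phi$ vanishes outside $Q_i$. Lemma~\ref{lem:interp}(iii) and $h_K^2\lesssim\tau$ give
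\begin{align*}
\sum_{K\in\TT^i}|\phi-\Pi_0\phi|_K^2\lesssim M^2\qquad\text{and}\qquad|\phi-\Pi_0\phi|_K\lesssim h_K^{d/2}M.
\end{align*}
By~\eqref{eq:rey}, the second bound implies $\Rey_K|\phi-\Pi_0\phi|_K\lesssim M\norm{u_\TT}_{\NN(K)}$. Hence~\eqref{eq:resbound} yields $|R(\phi)|\lesssim MH_i(1+\norm{u_\TT})\lesssim MH_i$, and~\eqref{eq:modes} follows.

\textbf{Step 5} (large cell Reynolds numbers)\textbf{:} We claim that
\begin{align}\label{eq:Re}
|R(\mathbf 1_{Q_i}e)|\lesssim Z_i+2^{-L_0/2}H_iD_i .
\end{align}
Since $\mathbf 1_{Q_i}(e-w)\in U(\TT)$, estimate~\eqref{eq:resbound} bounds the left-hand side by a multiple of $\sum_{K\in\TT^i}(1+\Rey_K)\eta(K)|w|_K$. For $I\in\mathcal I_L$ with $I\subseteq[t_{i-1},t_i]$, let $\widehat I$ be the intersection of its parent with $[t_{i-1},t_i]$. The patch $\NN(K)$ lies in $\widehat I_K\times\overline\Omega$. By~\eqref{eq:rey}, H\"older's inequality, the embedding $H_0^1\subset L^6$ and~\eqref{eq:strong},
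\begin{align*}
\Rey_K\lesssim h_K^{-d/6}\Big(\norm{\nabla u}_{\widehat I_K\times\Omega}+\norm{\nabla e}_{\widehat I_K\times\Omega}\Big)
\lesssim1+h_K^{-1/2}\norm{\nabla e}_{\widehat I_K\times\Omega}.
\end{align*}
The constant term contributes $\lesssim Z_i$. For fixed $I\in\mathcal I_L$, the patches $\NN^3(K)$ with $I_K=I$ lie in a time interval of length $\lesssim4^{-L}$. Lemma~\ref{lem:interp}(iii) and~\eqref{eq:strong} thus give $\sum_{K:I_K=I}|w|_K^2\lesssim4^{-L}$. Consequently,
\begin{align*}
\sum_{K\in\TT^i}h_K^{-1}\norm{\nabla e}_{\widehat I_K\times\Omega}^2|w|_K^2
\lesssim\sum_{L\ge L_0}2^{-L}\sum_{I\in\mathcal I_L,\ I\subseteq[t_{i-1},t_i]}\norm{\nabla e}_{\widehat I\times\Omega}^2
\lesssim2^{-L_0}D_i^2 .
\end{align*}
Cauchy--Schwarz proves~\eqref{eq:Re}.

\textbf{Step 6} (the energy estimate)\textbf{:} We test~\eqref{eq:res} with $\mathbf 1_{Q_i}e$. Using $B(u_\TT,e)\cdot e=0$ and $(\Pi p-p_\TT,\dive u_\TT)_{Q_i}=0$, we find
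\begin{align*}
\frac{y_i-y_{i-1}}2+\frac12\sum_{K\in\TT^i}\norm{J_K}_{S_K}^2+\nu\norm{\nabla e}_{Q_i}^2
=R(\mathbf 1_{Q_i}e)-(B(e,u),e)_{Q_i}-(p-\Pi p,\dive u_\TT)_{Q_i}.
\end{align*}
The last term is at most $Z_i$ in modulus. We insert~\eqref{eq:compact}, \eqref{eq:modes} and~\eqref{eq:Re}, and add a small multiple of~\eqref{eq:eff}. This gives constants $c,C>0$, independent of $L_0$, with
\begin{align*}
y_i-y_{i-1}+2c\,(D_i^2+H_i^2)\le CZ_i+C\tau\,y_{i-1}+C\big(2^{-L_0/2}+\tau\big)(D_i^2+H_i^2).
\end{align*}
Choose $L_0$ so large that $C(2^{-L_0/2}+\tau)\le c$. Then $y_i+c(D_i^2+H_i^2)\le(1+C\tau)y_{i-1}+CZ_i$. We multiply by $(1+C\tau)^{-i}\in[\exp(-C\tend),1]$ and sum over $i$ to conclude the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ns}]
The first inequality in~\eqref{eq:main} holds by convexity. Let $\ell_0$ be the number of cells of level less than $L_0$. Each step refines an element of lowest level, so $\TT_\ell$ contains none of these cells for $\ell\ge\ell_0$. Proposition~\ref{prop:cor} and Lemma~\ref{lem:loc} give~\eqref{eq:cor} and~\eqref{eq:loc} with $E_\ell:=\enorm{u-u_\ell}$.

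Lemma~\ref{lem:closure}, the first part of Theorem~\ref{thm:abstract}, and $\lambda_j\ge1$ show
\begin{align*}
N\lesssim1+\sum_{j<\ell}(\#\MM_j+1)\lesssim\Lambda_\ell .
\end{align*}
The second part of Theorem~\ref{thm:abstract} therefore bounds the terms $j\ge\ell_0$ in~\eqref{eq:main}. For $j<\ell_0$, all levels in $\TT_j$ are at most $j$, so $\lambda_j\le\#\TT_j\lesssim1$. Moreover, $E_j\lesssim1$ by~\eqref{eq:apriori}. These terms contribute $\lesssim\Lambda_\ell^{-1/2}\lesssim N^{-1/2}$. This proves~\eqref{eq:main} and the rates for $s\le1/2$.

Finally, $\sum_{K\in\TT}h_K^{d+2}\simeq1$ and H\"older's inequality imply
\begin{align}\label{eq:holder}
\norm{h^{-1}}\simeq\Big(\sum_{K\in\TT}h_K^d\Big)^{1/2}\lesssim(\#\TT)^{1/(d+2)}.
\end{align}
For $q=0$, we obtain $\norm{\partial_tu}_{L^1(Q)}\le\norm{h^{-1}}\norm{h\,\partial_tu}\lesssim(\#\TT)^{1/(d+2)}\err(\TT)$. If $u$ is not stationary, then $\sigma_n=\mathcal O(n^{-s})$ is only possible for $s\le1/(d+2)<1/2$.
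\end{proof}

\subsection{The implicit Euler method on polygons}
\noindent
In two dimensions and for regular data, no assumption on the solution remains, and the upper bound is matched by a lower bound in the same norm.

\begin{corollary}\label{cor:2d}
Let $d=2$, $q=0$, $u^0\in V\cap H^2(\Omega)^2$ and $f\in H^1(0,\tend;L^2(\Omega))^2$. Then a strong solution exists and
\begin{align*}
\enorm{u-\bar u_\ell}\lesssim(\#\TT_\ell)^{-1/4}\qquad\text{for all }\ell\ge0 .
\end{align*}
If $u$ is not stationary, then $\enorm{u-v}\gtrsim(\#\TT)^{-1/4}$ for every mesh $\TT$ and every $v\in L^2(0,\tend;H_0^1(\Omega))^2$ that is constant in time on each element.
\end{corollary}

We use two classical facts. First, for these data the weak solution satisfies $\partial_tu\in L^2(0,\tend;V)\cap L^\infty(0,\tend;L^2)$; see~\cite[Chapter~III, Theorem~3.5]{temam}. Second, the corner exponents of the stationary Stokes problem on a Lipschitz polygon have real parts above $1/2$; see~\cite{dauge,grisvard,kmr}. Let $\delta(x)$ be the distance from $x$ to the corners. Then there is $0<\beta<1/2$ such that the solution $(z,\pi)\in V\times L^2(\Omega)$ of $-\nu\Delta z+\nabla\pi=g$ satisfies
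\begin{align}\label{eq:stokes}
\norm{z}_{L^\infty(\Omega)}\lesssim\norm{z}_{W^{2,4/3}(\Omega)}\lesssim\norm{g}_{L^{4/3}(\Omega)},\qquad
\norm{\delta^\beta\nabla^2z}_\Omega+\norm{\delta^\beta\nabla\pi}_\Omega\lesssim\norm{g}_\Omega .
\end{align}

\begin{proof}[Proof of Corollary~\ref{cor:2d}]
\textbf{Step 1:} We have $u\in H^1(0,\tend;V)$, so $u$ is strong and $B(u,u)\in H^1(0,\tend;L^{3/2})$. The first estimate in~\eqref{eq:stokes} shows that $u$ is bounded. Hence $B(u,u)\in L^2(Q)^2$, and the second estimate gives $G:=\delta^\beta(|\nabla^2u|+|\nabla p|)\in L^2(Q)$.

By~\eqref{eq:ns}, $\partial_tu+\nabla p\in H^1(0,\tend;H^{-1})$ and $\partial_tu\in H^1(0,\tend;V^\star)$. Let $A_L$ denote averaging over the intervals of $\mathcal I_L$. Then
\begin{align*}
\norm{(1-A_L)\partial_tu}^2\le\norm{(1-A_L)\partial_tu}_{L^2(V)}\norm{(1-A_L)\partial_tu}_{L^2(V^\star)}\lesssim4^{-L}.
\end{align*}
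With Ne\v{c}as' inequality $\norm{\pi}_\Omega\lesssim\norm{\nabla\pi}_{H^{-1}(\Omega)}$ for $\pi$ of mean zero, we obtain
\begin{align}\label{eq:timeapprox}
\norm{\nabla(u-A_Lu)}+\norm{p-A_Lp}\lesssim2^{-L}.
\end{align}

\textbf{Step 2:} Let $\omega_L(x):=2^{-L}(2^{-L}+\delta(x))^{-\beta}$, so that $\omega_{L+1}^2\le\omega_L^2/2$. For small $H>0$, consider the cells $C$ of any level $L$ with $\max_{S_C}\omega_L>H$. This set is finite and closed under taking parents. It contains $\lesssim16^L\min\{1,(2^LH)^{-2/\beta}\}$ cells of level $L$. Since $2/\beta>4$, it has $\lesssim H^{-4}$ cells in total. Refining all of them gives, by Lemma~\ref{lem:closure}, a mesh $\TT$ with $\#\TT\lesssim H^{-4}$. Its elements of level $L$ satisfy $2^{-L}\lesssim H$ and $\omega_L\le H$ on $S_K$.

Let $P_L$ be the piecewise linear Scott--Zhang operator~\cite{sz} on $\mathcal S_L$. In two dimensions, $W^{1,1}\subset L^2$ is scale invariant. Thus, on $S\in\mathcal S_L$ with patch $\widetilde S$ and for almost every time,
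\begin{align*}
\norm{\nabla(u-P_Lu)}_S+\norm{p-P_Lp}_S\lesssim\norm{\delta^{-\beta}G}_{L^1(\widetilde S)}\le\norm{\delta^{-\beta}}_{\widetilde S}\norm{G}_{\widetilde S}\lesssim\norm{\omega_LG}_{\widetilde S}.
\end{align*}
On elements of level $L$, the operators $\Pi_0$ and $\Pi$ reproduce $A_{L-3}P_{L-3}u$ and $A_{L-3}P_{L-3}p$. Lemma~\ref{lem:interp} and~\eqref{eq:timeapprox} give
\begin{align*}
\sum_{K\in\TT\text{ of level }L}\Big(|u-\Pi_0u|_K^2+\norm{p-\Pi p}_K^2\Big)\lesssim4^{-L}+\int_Q\mathbf 1_{\{\omega_L\le CH\}}\,\omega_L^2G^2 .
\end{align*}
The sums over the occurring levels are geometric, so $\err(\TT)\lesssim H$. Hence $\sigma_n\lesssim(n+1)^{-1/4}$, and Theorem~\ref{thm:ns} gives the upper bound.

\textbf{Step 3:} If $v$ is constant in time on each element, then $v(t)-u^0$ is the sum of the jumps of $v$ up to time $t$. By~\eqref{eq:holder},
\begin{align*}
\norm{v(t)-u^0}_{L^1(\Omega)}\le\sum_{K\in\TT}|S_K|^{1/2}\norm{[v](t_K)}_{S_K}\lesssim(\#\TT)^{1/4}\enorm{u-v}.
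\end{align*}
Together with $\norm{u-v}_{L^1(Q)}\lesssim\enorm{u-v}$, this yields $\norm{u-u^0}_{L^1(Q)}\lesssim(\#\TT)^{1/4}\enorm{u-v}$.
\end{proof}

\subsection{Comparison with existing results}
\noindent
The established route to optimal rates~\cite{axioms} requires stability, reduction, discrete reliability and quasi-orthogonality. The last property follows from inf-sup stability for linear problems~\cite{infsup,gantumur} and from strong monotonicity for nonlinear ones~\cite{fn}. For the Poisson problem, optimality is also known for a modified and for the plain maximum strategy~\cite{dks,li}, and for D\"orfler marking with any parameter below one~\cite{ds}. The work~\cite{fnn} avoids quasi-orthogonality for explicit ODE solvers.

For linear parabolic equations, optimal rates are known for wavelet methods~\cite{ss09} and for adaptivity in time~\cite{fhn}. The closest result is the instance optimality of a space-time adaptive Radau method for the heat equation on meshes with time slabs~\cite{fgn}. A quasi-optimal discretization of parabolic problems on locally refined meshes is given in~\cite{dss}. For time-dependent incompressible flow, the literature provides a~priori estimates for discontinuous Galerkin time stepping~\cite{cw}, a~posteriori estimates and adaptive algorithms~\cite{bv,br}, and space-time formulations intended for wavelet methods~\cite{ss17}. We know of no earlier proof of optimal rates for an adaptive finite element method for~\eqref{eq:ns}, even for the time-dependent Stokes equations. Theorem~\ref{thm:ns} uses none of the four axioms, and no bound for the pressure error.

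Several ingredients have predecessors. Accumulating credits up to a threshold is the primal--dual method for covering problems~\cite{bye}, and credits proportional to squared errors appear in adaptive sampling for clustering~\cite{adk}. The range $s\le1/2$ is familiar from greedy approximation with general dictionaries~\cite{bcdd}. Averaging of iterates is classical for monotone operators without a potential~\cite{bruck}. Refining one additional largest element to avoid a fine initial mesh is due to~\cite{bhp}.

The result has the following limits. It concerns the marking~\eqref{eq:mark} and weighted means of the discrete solutions, not D\"orfler marking or the last iterate. Rates above $1/2$ are not obtained. The benchmark~\eqref{eq:sigma} contains the pressure and a weighted time derivative, which $\enorm{\cdot}$ does not measure; Corollary~\ref{cor:2d} closes this gap in its setting. We do not claim that the estimator is reliable, and the constants depend on the Reynolds number. Finally, optimality refers to the number of elements. For the number of adaptive steps we only have the bound $\ell\le\#\TT_\ell$.

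\end{document}
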